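\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem*{defn*}{Definition}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{Weak cosmic censorship in a scale invariant topology for the\\ spherically symmetric Einstein--Vlasov system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper, we study the spherically symmetric, asymptotically flat Einstein--Vlasov system for massive particles and compactly supported data of arbitrary size. Data are compared in the scale invariant norm $\|f\|=\iint|f|\,|x\times v|^{-1}dx\,dv$. We will show that, for every $T<\infty$, the data whose solution breaks down by Schwarzschild time $T$ form a nowhere dense set, and so do the data whose future null infinity has affine length at most $T$. We will deduce that a Baire generic datum of finite norm has a global weak solution, which is the limit of all classical solutions whose data converge to it. This gives a low regularity form of the weak cosmic censorship conjecture for collisionless matter. Genericity in $C^k$ topologies is not addressed.

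The proof combines an extension principle and a Cauchy stability statement, both modelled on work of Moschidis in the asymptotically AdS setting, with a derivation of the dynamics of crossing thin shells from the Einstein--Vlasov system.
\end{abstract}

\tableofcontents

\section{Introduction}

The \emph{weak cosmic censorship conjecture} asserts that, for generic asymptotically flat initial data and a reasonable matter model, the maximal development of the Einstein equations
\[
Ric_{\alpha\beta}-\tfrac12Rg_{\alpha\beta}=8\pi T_{\alpha\beta}
\]
has a complete future null infinity $\mathcal I^+$; see \cite{ChrCQG}. For a spherically symmetric scalar field, Christodoulou constructed naked singularities \cite{Chr94} and then proved that they are non-generic \cite{Chr99}. His notion of genericity refers to a scale invariant class of rough data, namely data of bounded variation. More recent results concern charged scalar fields \cite{AnTan} and scalar fields in $2+1$ dimensions \cite{Cic}.

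Dust forms naked singularities from smooth data \cite{Chr84}. This is usually attributed to the absence of velocity dispersion, which leads one to the \emph{Einstein--Vlasov system}. Its study in spherical symmetry was begun by Rein--Rendall \cite{RR}, who proved global existence in Schwarzschild coordinates for small data. Global existence in these coordinates implies that $\mathcal I^+$ is complete.

For large data, Rein--Rendall--Schaeffer \cite{RRS} showed that a first singularity can only occur on the axis; see also \cite{And07,And10}. Dafermos--Rendall \cite{DR} proved the corresponding statement for the maximal development, so that, by \cite{Daf}, one trapped sphere suffices for the completeness of $\mathcal I^+$. Special classes of large data are known to yield global solutions or black holes \cite{AKR08,AKR11}. For massless particles, Moschidis \cite{Mos} excluded singularities on the axis when $2m/r$ stays small, while singular solutions with unbounded or measure valued distribution functions were constructed in \cite{MG,RV}. The positive results in this list either restrict the data or assume a bound on the solution. We are not aware of an earlier result for generic large data.

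In this paper, we prove such a result. As in \cite{Chr99}, the topology is rough and scale invariant.

\subsection{Statement of the main results}

We consider metrics
\[
g=-e^{2\mu(t,r)}dt^2+e^{2\lambda(t,r)}dr^2+r^2g_{\mathbb S^2},\qquad e^{-2\lambda}=1-\frac{2m}{r},\qquad \mu(t,\infty)=0,
\]
coupled to a spherically symmetric distribution $f(t,x,v)\ge0$ of particles of rest mass $1$. Here $r=|x|$, and $v\in\mathbb R^3$ is the momentum in an orthonormal frame. The equations are recalled in Section \ref{sec:system}. A non-negative, spherically symmetric datum $f_0$ is called \emph{regular} if $f_0\in C^1_c(\mathbb R^6)$ and
\begin{equation}\label{eq:notrap}
\sup_{r>0}\frac{2m(r)}r<1,\qquad\text{where } m(r)=\iint_{|x|\le r}\sqrt{1+|v|^2}\,f_0\,dx\,dv .
\end{equation}
A regular datum has a unique classical solution on a maximal interval $[0,T_*(f_0))$.

\begin{defn*}
Fix an arbitrary $K>0$. We denote by $\mathcal X$ the set of non-negative, spherically symmetric, measurable functions $f_0$ which vanish outside $\{|x|\le K,\ |v|\le K\}$, satisfy \eqref{eq:notrap}, and have finite norm
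\begin{equation}\label{eq:norm}
\|f_0\|\doteq\iint\frac{|f_0(x,v)|}{|x\times v|}\,dx\,dv .
\end{equation}
\end{defn*}

The norm \eqref{eq:norm} is finite for all regular data. It is invariant under the scaling symmetry $f\mapsto\sigma^2f(\sigma t,\sigma x,v)$ of the system. With this norm, $\mathcal X$ is a Baire space in which smooth data are dense.

\subsubsection{Non-genericity of breakdown and of naked singularities}

Our main result is the following:

\begin{thm}\label{thm:main}
For every $T<\infty$, there is an open and dense set $\mathcal G_T\subset\mathcal X$ such that all regular data $f_0\in\mathcal G_T$ satisfy $T_*(f_0)>T$.
\end{thm}

To a smooth datum one can associate the affine length $\mathfrak L(f_0)\in(0,\infty]$ of future null infinity in its maximal development (see Definition \ref{def:length}). Completeness of $\mathcal I^+$ means that $\mathfrak L(f_0)=\infty$. Theorem \ref{thm:main} has the following geometric consequence:

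\begin{cor}\label{cor:wcc}
For every $T<\infty$, the set of smooth data in $\mathcal X$ with $\mathfrak L(f_0)\le T$ is nowhere dense, both in $\mathcal X$ and in its subspace of smooth data.
\end{cor}

\subsubsection{Global solutions for generic data}

Letting $T\to\infty$, we will obtain:

\begin{thm}\label{thm:generic}
There is a dense $G_\delta$ set $\mathcal G\subset\mathcal X$ such that each $f_0\in\mathcal G$ determines a unique triple $(f,\lambda,\mu)$, defined for all $t\ge0$, with the following property. Whenever regular data $f_{\nu}(0)\in\mathcal X$ converge to $f_0$, we have $T_*(f_{\nu}(0))\to\infty$ and, for every $T<\infty$,
\[
\sup_{0\le t\le T}\Big(\|f_\nu(t)-f(t)\|+\sup_r|\lambda_\nu-\lambda|+\sup_r|\mu_\nu-\mu|\Big)\to0 .
\]
The limit has a continuous metric and, on bounded time intervals, bounded momentum support. It is a weak solution of the Einstein--Vlasov system.
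\end{thm}

Weak solutions are defined in Definition \ref{def:weak}. The three statements above are proved in Section \ref{sec:proofs}.

\begin{rem*}
We do not prove that blow-up is non-generic in $C^k$ or in $L^\infty$: our perturbations are large in those norms. Nor do we prove that regular data with $T_*=\infty$ are dense. Regular data form a meagre subset of $\mathcal X$, so the information about classical solutions lies in the statements for each finite $T$.
\end{rem*}

\subsubsection{Cauchy stability and thin shells}

The weight in \eqref{eq:norm} matters. In the unweighted $L^1$ norm, a datum that collapses to a black hole can be made arbitrarily small by scaling. The next result shows that nothing of this kind happens in $\mathcal X$.

\begin{thm}\label{thm:stabintro}
There are $\varepsilon,C>0$, depending only on $K$, such that regular data in $\mathcal X$ with $\|f_0\|\le\varepsilon$ have $T_*=\infty$ and satisfy $2m/r\le C\|f_0\|$ for all time. Moreover, on a compact time interval, every classical solution whose support avoids $\{x\times v=0\}$ is Cauchy stable with respect to \eqref{eq:norm}.
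\end{thm}

The two assertions are Corollary \ref{cor:small} and Theorem \ref{thm:stab}. The latter only requires \emph{weak} convergence of the data.

The idea behind Theorem \ref{thm:stabintro} comes from \cite{Mos}. The change in the energy of a particle is expressed through a spacetime integral of curvature, and this integral is controlled near the axis by scale invariant quantities, using the conservation of the number of particles of each angular momentum. The resulting estimates do not involve the pointwise size of $f$. Away from the axis, curvature integrals were used earlier in \cite{DR,And07,And10}.

Estimates of this kind allow us to concentrate the matter into thin shells. We will prove:

\begin{thm}\label{thm:shellintro}
Almost every configuration of finitely many self-gravitating, freely crossing thin shells of particles with non-zero angular momentum has a global evolution in Schwarzschild time. On bounded time intervals, this evolution is a limit of classical solutions of the Einstein--Vlasov system.
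\end{thm}

The precise statements are Propositions \ref{prop:ae}, \ref{prop:limit} and \ref{prop:weakdense}. Theorem \ref{thm:main} is then obtained as follows. A shell cannot reach the axis in an untrapped spacetime, since its radius is bounded below by its rest mass. At a given time, we replace the matter in a small ball $\{r\le R\}$ by many nearly thin shells. By weak Cauchy stability, this hardly affects the past of the solution. On the other hand, it guarantees existence for a further time step whose length does not depend on the shells. After finitely many steps we reach time $T$. The number of particles that have entered $\{r<2R\}$ by then is $O(R)$, so the initial datum has changed little in norm.

Several other ideas are borrowed. The equations for a shell are Israel's junction conditions \cite{Isr}; see \cite{GR} for shells of counter-rotating particles and \cite{AndShell} for a static thin shell limit. The Hamiltonian structure of shell dynamics and the conservation laws at a crossing are known in the physics literature \cite{HK,LMW,FM}; we verify what we need directly. Our use of an invariant volume to avoid a set of codimension two follows Aizenman \cite{Aiz}. Theorem \ref{thm:stab} is analogous to weak--strong stability for the one dimensional Vlasov--Poisson equation \cite{Hau}. The category argument is of the type used in \cite{LY}.

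\subsection{Outline of the paper}

The remaining sections have the following content:
\begin{itemize}
\item Section \ref{sec:system} recalls the equations and rewrites them in a frame in which the force on a particle contains no pointwise matter terms.
\item Section \ref{sec:ext} contains the extension principles.
\item Section \ref{sec:stab} establishes Cauchy stability under weak convergence.
\item Section \ref{sec:shell} derives the thin shell limit.
\item Section \ref{sec:proofs} completes the proofs of the main results.
\item Appendix \ref{app:shell} treats the finite dimensional dynamics of shells, and Appendix \ref{app:scri} bounds $\mathfrak L$ from below in terms of $T_*$.
\end{itemize}

\section{The spherically symmetric Einstein--Vlasov system}\label{sec:system}

In this section, we will fix our notation and collect the identities used later.

\subsection{The equations in Schwarzschild coordinates}

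Set $w\doteq x\cdot v/r$, $l\doteq|x\times v|$ and $E\doteq\sqrt{1+|v|^2}$. A spherically symmetric $f$ is a function of $(t,r,w,l)$. The Vlasov equation states that $f$ is constant along the characteristics
\begin{equation}\label{eq:char}
\dot r=e^{\mu-\lambda}\frac wE,\qquad \dot w=-\lambda_tw-e^{\mu-\lambda}\mu_rE+e^{\mu-\lambda}\frac{l^2}{r^3E},\qquad\dot l=0 .
\end{equation}
With
\[
(\rho,j,p,p_T)\doteq\int\Big(E,\,w,\,\frac{w^2}E,\,\frac{l^2}{2r^2E}\Big)f\,dv,\qquad m\doteq\int_0^r4\pi s^2\rho\,ds,
\]
the Einstein equations are
\begin{gather}
e^{-2\lambda}=1-\frac{2m}r,\qquad\mu_r=e^{2\lambda}\Big(\frac m{r^2}+4\pi rp\Big),\qquad\lambda_t=-4\pi re^{\mu+\lambda}j,\label{eq:E1}\\
\partial_r(e^{\mu-\lambda}\mu_r)-\partial_t(e^{\lambda-\mu}\lambda_t)=e^{\mu+\lambda}\Big(4\pi(\rho-p)+8\pi p_T-\frac{2m}{r^3}\Big).\label{eq:E2}
\end{gather}
We will use the following local theory; see also \cite[Section 2]{And10}.

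\begin{thm}[Rein--Rendall \cite{RR}]\label{thm:RR}
Every regular datum has a unique classical solution on a maximal interval $[0,T_*)$, with $f\in C^1$ and with $f(t)$ regular for each $t$. If $T_*<\infty$, then $E$ is unbounded on $\supp f$.
\end{thm}

The system is invariant under $(t,v)\mapsto(-t,-v)$, and the ADM mass $M\doteq m(t,\infty)$ is conserved. The flow \eqref{eq:char} carries the measure $e^{\lambda(0)}dx\,dv$ to $e^{\lambda(t)}dx\,dv$. Hence the \emph{particle number}
\[
dN\doteq e^\lambda f\,dx\,dv
\]
can be viewed as a time independent measure on the set of characteristics. Characteristics in $\supp f$ will be called \emph{particles}, and will be labelled by $a,a'$.

Note that $|j|\le\rho$ and $p+2p_T\le\rho$. We set
\[
c\doteq e^{\mu-\lambda},\qquad\beta\doteq e^{\mu+\lambda}.
\]
Since $(\mu+\lambda)_r=4\pi re^{2\lambda}(\rho+p)\ge0$, we have $|\dot r|\le c\le\beta\le1$.

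\subsection{A parallel frame along the slices}

Define $\varpi$, $b$, the rapidity $\chi$ and the rate $\tau$ by
\[
\varpi\doteq\sqrt{1+\frac{l^2}{r^2}},\qquad b\doteq-\partial_r\log\varpi=\frac{1-\varpi^{-2}}r,\qquad(E,w)=\varpi(\cosh\chi,\sinh\chi),\qquad\tau\doteq\frac{e^\mu}{\cosh\chi}.
\]
From \eqref{eq:char} we obtain $\dot r=c\tanh\chi$ and $\dot\chi=cb-c\mu_r-c^{-1}\lambda_t\dot r$. Let
\[
\psi(t,r)\doteq\int_r^\infty c^{-1}\lambda_t\,ds=-\int_r^\infty4\pi se^{2\lambda}j\,ds,\qquad k\doteq c\mu_r+\psi_t,\qquad\eta\doteq\chi-\psi .
\]
Thus $\eta$ is the rapidity in a frame which is parallel along the radial curves of each slice. The characteristic equations become
\begin{equation}\label{eq:motion}
\dot r=c\tanh(\eta+\psi),\qquad\dot\eta=cb-k .
\end{equation}
The function $k$ vanishes at infinity, and $k_r$ is the left hand side of \eqref{eq:E2}. Therefore $|k_r|\le8\pi\rho+2m/r^3$ and, for $r\le r_0\le\infty$,
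\begin{equation}\label{eq:kbound}
|k(t,r)-k(t,r_0)|\le3\int_0^{r_0}\frac{dm(t,s)}{\max\{r,s\}^2}.
\end{equation}

On a fixed slice, the fields $Z\doteq(\lambda,\mu,\psi,k)$ satisfy
\begin{equation}\label{eq:radial}
\begin{aligned}
d\lambda&=e^\lambda\frac\varpi r\cosh\chi\,dN-\frac{e^{2\lambda}-1}{2r}\,dr,& d\psi&=e^\lambda\frac\varpi r\sinh\chi\,dN,\\
d\mu&=e^\lambda\frac\varpi r\sinh\chi\tanh\chi\,dN+\frac{e^{2\lambda}-1}{2r}\,dr,\qquad& dk&=\tau\frac{\varpi(1+rb)}{r^2}\,dN-\frac{2\beta m}{r^3}\,dr .
\end{aligned}
\end{equation}
Here $\chi=\eta+\psi$, and the terms containing $dN$ are understood to be pushed forward to the $r$-axis. We abbreviate \eqref{eq:radial} as
\begin{equation}\label{eq:abstract}
dZ=H_0(r,Z)\,dr+H_1(r,Z,\eta,l)\,dN,
\end{equation}
with $H_0,H_1$ smooth for $r>0$. Outside the matter we have $m=M$, $\beta=1$, $\psi=0$ and $k=M/r^2$. We also record that
\begin{equation}\label{eq:dc}
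dm=e^{-\lambda}E\,dN,\qquad dc=-\tau\frac\varpi r\,dN+\frac{2\beta m}{r^2}\,dr .
\end{equation}

For a $C^1$ function $\theta(t)$ and two particles $a,a'$, consider the signed distance
\begin{equation}\label{eq:xi}
\xi_{aa'}\doteq\int_{r_{a'}}^{r_a}e^\lambda\cosh(\theta+\psi)\,dr .
\end{equation}
Since $e^\mu\psi_r=-e^\lambda\lambda_t$, we have
\[
\partial_t\big(e^\lambda\cosh(\theta+\psi)\big)+\partial_r\big(e^\mu\sinh(\theta+\psi)\big)=(\dot\theta+k)e^\lambda\sinh(\theta+\psi).
\]
Together with \eqref{eq:motion}, this yields
\begin{equation}\label{eq:xidot}
\dot\xi_{aa'}=\tau_a\sinh(\eta_a-\theta)-\tau_{a'}\sinh(\eta_{a'}-\theta)+\int_{r_{a'}}^{r_a}(\dot\theta+k)e^\lambda\sinh(\theta+\psi)\,dr .
\end{equation}

\begin{defn}\label{def:weak}
Let $f(t)\ge0$ be continuous in $t$ with respect to \eqref{eq:norm}, with bounded support on bounded time intervals, and let $\lambda,\mu$ be continuous. Define $\psi$ and $k$ by integrating \eqref{eq:radial} from infinity. We call $(f,\lambda,\mu)$ a \emph{weak solution} if \eqref{eq:E1}, \eqref{eq:E2} and the continuity equation for the image of $N$ in the variables $(r,\eta,l)$, with velocity field \eqref{eq:motion}, hold in the sense of distributions on $\{r>0\}$.
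\end{defn}

\subsection{The space of initial data}

Since $1/r\le|v|/l$, the map $f_0\mapsto m/r$ is Lipschitz from the norm \eqref{eq:norm} to $L^\infty$ on functions supported in $\{|v|\le K\}$. Thus $\mathcal X$ is a relatively open subset of a closed cone in a Banach space, and hence a Baire space. By truncation and mollification in $(r,w,l)$, the smooth data with compact support in $\{|x|<K,\ |v|<K,\ l>0\}$ are dense in $\mathcal X$.

\section{Extension principles for classical solutions}\label{sec:ext}

In this section, we will establish two continuation criteria. None of the constants in their statements depends on the pointwise size of $f$.

\subsection{Estimates away from $r=0$}

The first lemma is a variant of estimates in \cite{RRS,And10}.

\begin{lem}\label{lem:ext}
Let $r_0,T,\Lambda>0$, and consider a classical solution with $M\le\Lambda$ and $\lambda(0,r)\le\Lambda$ for $r\ge r_0$. There is a constant $A=A(r_0,T,\Lambda)$ such that $|Z|\le A$ in the region $\{r\ge r_0,\ t\le T,\ t<T_*\}$. Along any segment of a characteristic in this region, $E$ changes by at most a factor depending on $(r_0,T,\Lambda)$.
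\end{lem}

\begin{proof}
By \eqref{eq:E1},
\[
(\partial_t-c\,\partial_r)\lambda=\beta\Big(\frac m{r^2}-4\pi r(\rho+j)\Big)\le\frac1{2r}.
\]
An ingoing null ray, followed to the past, remains in $\{r\ge r_0\}$. Hence $\lambda\le\Lambda'\doteq\Lambda+T/(2r_0)$ in our region. Integrating from infinity, we find $|\mu|,|\psi|\le2e^{2\Lambda'}M/r_0$ and $|k|\le3M/r_0^2$. The last assertion follows from $E=\varpi\cosh(\eta+\psi)$, because $|\frac d{dt}\log\varpi|\le1/r_0$ and $|\dot\eta|\le1/r_0+A$.
\end{proof}

\begin{lem}\label{lem:local}
For $R,\Lambda>0$ there is a $\Delta=\Delta(R,\Lambda)\in(0,R]$ with the following property. Let $f_0,f_0'$ be regular data which coincide on $\{r\le R\}$. Assume that $f_0'$ satisfies $M'\le\Lambda$, $\lambda'\le\Lambda$ on $\{r\ge R/2\}$, and $T_*(f_0')>R/2$. Then $T_*(f_0)>\Delta$.
\end{lem}

\begin{proof}
Reparametrise both solutions by the proper time $s$ of the axis. They then solve \eqref{eq:char}--\eqref{eq:E1} with the normalisation $\mu(s,0)=0$. In this gauge, the characteristic vector field $V$ at radius $r$, written in the variables $(x,v)$, depends only on the restriction of $f(s)$ to $\{|x|\le r\}$. By \eqref{eq:E1}, on a compact interval of common existence and for bounded $v$,
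\[
|V-V'|\le C\sup_{|x|\le r}|f(s)-f'(s)|.
\]
The derivative of $f-f'$ along a characteristic of $f'$ is $(V'-V)\cdot\nabla f$. Let $\mathcal D$ be the region inside the ingoing null ray of the primed solution issuing from $(0,R)$. Backward characteristics of $f'$ remain in $\mathcal D$, so Gronwall's inequality shows that the two solutions coincide in $\mathcal D$ as long as both exist.

We return to the original gauge. Let $t'(t)$ be the Schwarzschild time of $f'$ with the same value of $s$ as the Schwarzschild time $t$ of $f$. While $t'\le R/2$, the region $\mathcal D$ contains $\{r\le R/2\}$, and therefore
\[
\frac{dt'}{dt}=e^{\mu(t,R/2)-\mu'(t',R/2)}\le e^{A},\qquad A=A(R/2,R/2,\Lambda).
\]
Set $\Delta\doteq e^{-A}R/4$. For $t<\min\{\Delta,T_*(f_0)\}$ we obtain $t'\le R/4$, so $E$ is bounded on $\supp f\cap\{r\le R/2\}$. For a particle in $\{r>R/2\}$, we apply Lemma \ref{lem:ext} from the last time it was at $r=R/2$, or else from $t=0$. Thus $E$ is bounded on $\supp f$, and Theorem \ref{thm:RR} gives $T_*(f_0)>\Delta$.
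\end{proof}

\subsection{Extension along $r=0$ when few particles approach the axis}

\begin{thm}\label{thm:axis}
For any $r_0,T,\Lambda>0$ there are $\varepsilon_0,P>0$ with the following property. Consider a classical solution whose datum satisfies $M\le\Lambda$, $\lambda\le\Lambda$, and $E\le\Lambda$ on its support. Let $0<t_1\le\min\{T,T_*\}$ be finite, and let $\mathcal A$ be the set of particles which visit $\{r\le r_0\}$ during $[0,t_1)$. If
\[
\varepsilon\doteq\int_{\mathcal A}\frac{dN}l\le\varepsilon_0,
\]
then $t_1<T_*$ and, on $[0,t_1]$,
\begin{equation}\label{eq:axisconcl}
E\le P\ \text{ on }\supp f,\qquad\int_0^{r_0}\frac{dm}r\le P^2\varepsilon .
\end{equation}
The statement also holds for $r_0=T=\infty$.
\end{thm}

\begin{proof}
Let $A$ be the constant of Lemma \ref{lem:ext}; when $r_0=T=\infty$, read $A=AT=0$ below. Set $L\doteq A+1$. The constants $C$ will depend on $(r_0,T,\Lambda)$, but not on $P$ or $\varepsilon_0$. By continuity and Theorem \ref{thm:RR}, it suffices to assume that $E\le P$ on $\supp f$ up to some time $t_2<t_1$, and to improve this bound to $P/2$.

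\medskip\noindent\emph{Step 1: Bounds for the fields.} Every particle satisfies $r\ge l/P$, and $dm\le P\,dN$. This gives the second bound in \eqref{eq:axisconcl}. Consequently, $m/r\le P^2\varepsilon$ for $r\le r_0$, and $\int_0^{r_0}mr^{-2}dr\le P^2\varepsilon$. We require that $P^2\varepsilon_0\le1/16$. Then $\lambda$, $\mu$ and $\psi$ oscillate by at most $4P^2\varepsilon$ on $[0,r_0]$, so that
\begin{equation}\label{eq:L}
|\lambda|,|\mu|,|\psi|\le L\quad\text{and}\quad c\ge e^{-2L}\qquad\text{for all }r .
\end{equation}
Moreover, \eqref{eq:kbound} yields, for all $r$,
\begin{equation}\label{eq:kaxis}
|k(t,r)|\le A+3P\int_{\mathcal A}\frac{dN}{\max\{r,l/P\}^2}.
\end{equation}

\medskip\noindent\emph{Step 2: The time spent by a fast particle near the axis.} Let $E_*\doteq\max\{\Lambda,2\cosh3L\}$. Fix a particle with positive angular momentum, and an interval $I\subset[0,t_2]$ on which its energy is at least $E_*$. Set
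\[
J\doteq\int_I|k(t,r(t))|\,dt<\infty .
\]
We claim that, for every $\sigma>0$,
\begin{equation}\label{eq:time}
\big|\{t\in I:\ r(t)<\sigma\}\big|\le C(1+J)\sigma .
\end{equation}

Let $\phi(\eta)$ be the truncation of $\eta$ to $[-2L,2L]$. When $|\eta|\le2L$, we have $|\chi|\le3L$, hence $\varpi\ge2$ and $b\ge1/(2r)$. Integrating $\frac d{dt}\phi(\eta)$ and using \eqref{eq:motion}, we obtain
\[
\int_{I\cap\{|\eta|\le2L\}}cb\,dt\le4L+J .
\]
This proves \eqref{eq:time} for the times at which $|\eta|\le2L$. Next, since $cb\ge0$,
\[
\frac d{dt}\big(\min\{r,\sigma\}\phi(\eta)\big)\ge1_{\{r<\sigma\}}\,\dot r\,\phi(\eta)-\sigma|k| ,
\]
so that $\int_{I\cap\{r<\sigma\}}\dot r\,\phi(\eta)\,dt\le(4L+J)\sigma$. When $|\eta|>2L$, the rapidities $\chi$ and $\eta$ have the same sign and $|\chi|\ge1$, so the integrand is at least $1/C$. At the other times, whose measure we have just estimated, it is at least $-2L$. The claim follows.

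For $\sigma_0>0$, the bound \eqref{eq:time} gives
\[
\int_I\frac{dt}{\max\{r(t),\sigma_0\}^2}=\int_{\sigma_0}^\infty\frac2{\sigma^3}\big|\{t\in I:\ r(t)<\sigma\}\big|\,d\sigma\le\frac{C(1+J)}{\sigma_0}.
\]
Inserting this in \eqref{eq:kaxis}, we find $J\le AT+CP^2\varepsilon_0(1+J)$. We require that $CP^2\varepsilon_0\le1/2$, and conclude that $J\le2AT+1$.

\medskip\noindent\emph{Step 3: The energy of a fast particle.} By \eqref{eq:motion},
\[
\frac d{dt}\log(\varpi\cosh\eta)=cb\,(\tanh\eta-\tanh\chi)-k\tanh\eta .
\]
In view of \eqref{eq:L}, we have $|\tanh\eta-\tanh\chi|\le C\cosh^{-2}\eta$. Integrating $\frac d{dt}\tanh\eta$, we also have $\int_Icb\cosh^{-2}\eta\,dt\le2+J$. Thus $\varpi\cosh\eta$, and with it $E$, changes by at most a factor $C$ on $I$. Since $E\le E_*$ initially, we infer that $E\le CE_*$ for all particles with $l>0$, and by continuity for all particles. It remains to choose $P\doteq2CE_*$, and then $\varepsilon_0$ according to the two requirements above.
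\end{proof}

\begin{cor}\label{cor:small}
There are $\varepsilon,C>0$, depending only on $K$, such that regular data in $\mathcal X$ with $\|f_0\|\le\varepsilon$ satisfy $T_*=\infty$ and $2m/r\le C\|f_0\|$ for all $t\ge0$.
\end{cor}

\begin{proof}
Initially, $M$, $\lambda$ and $\int dN/l$ are all $O(\|f_0\|)$. Apply Theorem \ref{thm:axis} with $r_0=T=\infty$.
\end{proof}

\section{Cauchy stability under weak convergence}\label{sec:stab}

Weak convergence of measures, denoted by $\rightharpoonup$, is always tested against continuous functions.

\begin{thm}\label{thm:stab}
Let $\bar f$ be a classical solution on $[0,T]$ with $l>0$ on its support. Let $f_\nu(0)\ge0$ be spherically symmetric $C^1$ functions, supported in a fixed set $\mathcal K=\{|x|,|v|\le K'\}$, such that
\[
l^{-1}f_\nu(0)\,dx\,dv\rightharpoonup l^{-1}\bar f(0)\,dx\,dv .
\]
Then, for large $\nu$, the datum $f_\nu(0)$ is regular and $T_*(f_\nu(0))>T$. Furthermore, the following hold on $[0,T]$:
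\begin{enumerate}
\item $E$ is bounded on $\supp f_\nu$ uniformly in $\nu$, and $(\lambda_\nu,\mu_\nu,\psi_\nu)\to(\bar\lambda,\bar\mu,\bar\psi)$ uniformly.
\item For every $l_0>0$, the characteristics $(r,w)$ of $f_\nu$ starting in $\mathcal K\cap\{l\ge l_0\}$ converge uniformly to those of $\bar f$.
\item If $\|f_\nu(0)-\bar f(0)\|\to0$, then $\sup_t\|f_\nu(t)-\bar f(t)\|\to0$.
\end{enumerate}
\end{thm}

\begin{proof}
We may take $l_0$ so small that $\bar f$ vanishes for $l\le2l_0$. Set $\mathcal C\doteq\mathcal K\cap\{l\ge l_0\}$. Constants may depend on $\bar f$, $K'$, $l_0$ and $T$, but not on $\nu$.

\medskip\noindent\emph{Step 1: A priori bounds.} The hypothesis implies that $\iint_{l\le l_0}f_\nu(0)/l\to0$ and that $f_\nu(0)\rightharpoonup\bar f(0)$. The monotone functions $m_\nu(0,\cdot)$ have a continuous limit, so they converge uniformly. For $r\le l_0/K'$, only particles with $l\le l_0$ contribute to $m_\nu(0,r)$, so $m_\nu/r\to0$ uniformly there. Therefore $f_\nu(0)$ is regular for large $\nu$, $\lambda_\nu(0)\to\bar\lambda(0)$ uniformly, and $N_\nu\rightharpoonup\bar N$ as measures on initial points. Treating the positive and negative parts of $w$ separately, we see in the same way that $\psi_\nu(0)\to\bar\psi(0)$ uniformly on $\{r\ge l_0/K'\}$.

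The characteristics of $\bar f$ starting in $\mathcal C$ have bounded energy, so they remain in $\{r\ge2r_0\}$ for some $r_0>0$. Let $t_\nu\le T$ be the supremum of the times up to which $f_\nu$ exists and its characteristics from $\mathcal C$ remain in $\{r>r_0\}$. Before $t_\nu$, only particles with $l<l_0$ can visit $\{r\le r_0\}$. For large $\nu$, Theorem \ref{thm:axis} thus gives $t_\nu<T_*(f_\nu(0))$ and, on $[0,t_\nu]$,
\begin{equation}\label{eq:stabap}
E\le P\ \text{ on }\supp f_\nu,\qquad\int_0^{r_0}\frac{dm_\nu}r=o(1).
\end{equation}
By Lemma \ref{lem:ext}, all arguments of $H_0$ and $H_1$ below range in a fixed compact set.

\medskip\noindent\emph{Step 2: Convergence of the characteristics.} For $t\le t_\nu$, let
\[
D(t)\doteq\sup_{a\in\mathcal C}\big(|r_\nu-\bar r|+|\eta_\nu-\bar\eta|\big)(t,a),
\]
so that $D(0)=o(1)$. Since $\bar f$ is bounded, $\bar N\{|\bar r(t,a)-r|\le\sigma\}\le C\sigma$. Weak convergence is uniform over bounded equicontinuous families of test functions. Approximating indicator functions of intervals from above and below by Lipschitz functions, we deduce that
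\begin{gather}
N_\nu\{a\in\mathcal C:\ |\bar r(t,a)-r|\le\sigma\}\le C\sigma+o(1),\label{eq:w1}\\
\int_{\mathcal C}1_{\{\bar r>r\}}H_1\big(\bar r,\bar Z(t,\bar r),\bar\eta,l\big)\,(dN_\nu-d\bar N)=o(1),\label{eq:w2}
\end{gather}
uniformly in $t\le T$, $r\ge r_0$ and $\sigma\ge0$.

We integrate \eqref{eq:abstract} inwards from $r_1\doteq K'+T$, where $Z_\nu-\bar Z=o(1)$ because $M_\nu\to\bar M$. In the term
\[
\int1_{\{r_\nu>r\}}H_1\big(r_\nu,Z_\nu(t,r_\nu),\eta_\nu,l\big)\,dN_\nu ,
\]
we first replace $Z_\nu$ by $\bar Z$, and discard the particles outside $\mathcal C$, whose number is $o(1)$. We then replace $(r_\nu,\eta_\nu)$ by $(\bar r,\bar\eta)$. Since $\bar Z$ is Lipschitz, \eqref{eq:w1} shows that this costs $CD+o(1)$. Finally, we use \eqref{eq:w2}. The result is
\[
|Z_\nu-\bar Z|(t,r)\le CD(t)+o(1)+C\int_r^{r_1}|Z_\nu-\bar Z|\,(dr+dN_\nu),\qquad r\ge r_0 .
\]
The measure $dr+dN_\nu$ on $[r_0,r_1]$ is absolutely continuous and has bounded total mass. Gronwall's inequality in $r$ therefore gives
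\begin{equation}\label{eq:ZD}
\sup_{r\ge r_0}|Z_\nu-\bar Z|(t,r)\le CD(t)+o(1).
\end{equation}
From \eqref{eq:motion} and \eqref{eq:ZD}, we obtain $D(t)\le o(1)+C\int_0^tD$. Hence $D=o(1)$, which forces $t_\nu=T$ for large $\nu$. Assertions 1 and 2 follow; on $\{r\le r_0\}$, where $\bar f$ vanishes, we use \eqref{eq:stabap} as in Step 1 of the proof of Theorem \ref{thm:axis}.

\medskip\noindent\emph{Step 3: Convergence in norm.} The flow $\Phi_\nu$ of $f_\nu$ from time $0$ to time $t$ transports the measure $d\mathfrak m_\nu\doteq l^{-1}e^{\lambda_\nu}dx\,dv$. Moreover, $\bar f(t)\circ\Phi_\nu\to\bar f(0)$ uniformly on $\mathcal C$. Under the hypothesis of assertion 3, we thus have
\[
\int_{\Phi_\nu(\mathcal C)}|f_\nu(t)-\bar f(t)|\,d\mathfrak m_\nu(t)=\int_{\mathcal C}|f_\nu(0)-\bar f(t)\circ\Phi_\nu|\,d\mathfrak m_\nu(0)\to0 .
\]
The integral of $f_\nu(t)$ over the complement of $\Phi_\nu(\mathcal C)$ tends to zero by Step 1. The total integrals of $f_\nu(t)$ and $\bar f(t)$ against $\mathfrak m_\nu(t)$ both tend to $\int d\bar N/l$. Hence the integral of $\bar f(t)$ over the complement tends to zero as well. All these limits are uniform in $t$.
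\end{proof}

\section{The thin shell limit}\label{sec:shell}

In this section, we will show that data with a long time of existence are dense with respect to weak convergence. They will be obtained by smoothing configurations of thin shells.

\subsection{Configurations of shells}

Fix $n\ge1$, particle numbers $N_i>0$ and angular momenta $l_i>0$, for $1\le i\le n$. Given a mass $M$, radii $0<r_1\le\dots\le r_n$ and rapidities $\eta_1,\dots,\eta_n$, we construct fields by integrating \eqref{eq:abstract} inwards as follows.

In the $i$-th \emph{gap}, which lies between shells $i$ and $i+1$ ($0\le i\le n$), we set $dN=0$. The quantities
\[
m=m_i,\qquad\beta=\beta_i,\qquad\psi=\psi_i,\qquad k-\beta m/r^2=\kappa_i
\]
are then constant, and $(m_n,\beta_n,\psi_n,\kappa_n)=(M,1,0,0)$.

Across shell $i$, we freeze $(r,\eta,l)=(r_i,\eta_i,l_i)$ and solve $dZ/dN=H_1$ over an interval of length $N_i$. Set
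\[
y\doteq e^{-\lambda}\sinh\chi,\qquad z\doteq e^{-\lambda}\cosh\chi,\qquad q\doteq N_i\varpi/r .
\]
By \eqref{eq:radial}, $y$ and $\tau$ are constant across the shell, while $z$, $c=\tau z$ and $k$ are affine in $N$. Denoting the outer and inner values by $+$ and $-$, we find
\begin{equation}\label{eq:jump}
z_--z_+=q,\qquad k_+-k_-=\frac{\tau q(1+rb)}r,\qquad m_+-m_-=\frac{rq}2(z_++z_-).
\end{equation}

\begin{defn}
We call $(M,r_i,\eta_i)$ a \emph{configuration} if the construction gives $2m_i<r_i$ for $1\le i\le n$, and $m_0=0$. Its equations of motion are the averages of \eqref{eq:motion} across each shell:
\begin{equation}\label{eq:shell}
\dot M=0,\qquad\dot r_i=\tau y,\qquad\dot\eta_i=\tfrac12\tau(z_++z_-)b-\tfrac12(k_++k_-).
\end{equation}
The other orderings of the shells are treated in the same way. A configuration is a \emph{crossing} if exactly one pair of shells has equal radii, and the rapidities of this pair differ. Any other configuration with two equal radii is \emph{degenerate}.
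\end{defn}

For a fixed ordering, the right hand side of \eqref{eq:shell} extends smoothly across equal radii. At a crossing of shells $i$ and $i'$, evaluating $c$ and $\psi$ in the gap between them gives
\[
\dot r_i-\dot r_{i'}=c\big(\tanh(\eta_i+\psi)-\tanh(\eta_{i'}+\psi)\big).
\]
For either ordering, this has the sign of $\eta_i-\eta_{i'}$. A trajectory therefore continues uniquely through a crossing, in both time directions: the ordering is switched, and $(M,r_i,\eta_i)$ is kept continuous.

Let $y_i$ be the value of $y$ on shell $i$. The variables $(r_i,y_i)$ are smooth coordinates on the configurations with a given ordering. Indeed, starting from $m_0=0$, one determines successively
\[
z_-=\sqrt{1-2m_{i-1}/r_i+y_i^2},\qquad z_+=z_--q,
\]
and then $m_i$, subject to the open condition $z_+>|y_i|$. The values of $\psi$ and $\eta_i$ are then recovered from the outside. In Appendix \ref{app:shell}, we check that configurations remain configurations under the evolution, and we prove:

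\begin{prop}\label{prop:ae}
For Lebesgue almost every configuration $(r_i,y_i)$, the trajectory exists for all $t\ge0$, is never degenerate, and has finitely many crossings in each bounded time interval.
\end{prop}

We will call such a trajectory \emph{global}.

\subsection{Convergence of concentrated solutions}

We consider classical solutions $f_\nu$ whose particles are divided into \emph{bunches} $B_1,\dots,B_n$, which depend on $\nu$. We say that they \emph{concentrate} at $(r_i,\eta_i)$ at time $t$ if, for each $i$, the image of $N_\nu|_{B_i}$ in the variables $(r,\eta,l)$ converges weakly to $N_i\delta_{(r_i,\eta_i,l_i)}$.

\begin{lem}\label{lem:average}
Suppose that, at some fixed time, the bunches concentrate at points $(r_i,\eta_i)$ with distinct radii. Suppose also that $M_\nu\to M$, that the fields $Z_\nu$ are uniformly bounded, and that $(r,\eta,l)$ ranges over a fixed compact subset of $\{r>0\}$ on $\supp f_\nu$. Then $(M,r_i,\eta_i)$ is a configuration, and the averages of $\dot r$ and $\dot\eta$ over $B_i$ converge to the right hand sides in \eqref{eq:shell}.
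\end{lem}

\begin{proof}
Parametrise the $r$-axis by $\sigma=r+N_\nu\{a:\ r_a\le r\}$. As functions of $\sigma$, both $r$ and $Z_\nu$ are uniformly Lipschitz. The first converges to a function which equals $r_i$ on an interval $S_i$ of length $N_i$, and has slope $1$ outside these intervals. The distribution of $\sigma$ on $B_i$ converges to Lebesgue measure on $S_i$. In the integrated form of \eqref{eq:abstract}, replacing $(r,\eta,l)$ by $(r_i,\eta_i,l_i)$ on $B_i$ causes an error $o(1)$. Hence every uniform limit of $Z_\nu$ solves $dZ/d\sigma=H_1(r_i,Z,\eta_i,l_i)$ on $S_i$, and the vacuum equations elsewhere. This is the construction above, and $m_0=0$ because the solutions are flat near the axis. For the same reason, the averages of \eqref{eq:motion} over $B_i$ converge to the averages over $S_i$.
\end{proof}

\begin{prop}\label{prop:limit}
Let $(M,r_i(t),\eta_i(t))$ be a global trajectory whose initial radii are distinct. Let $f_\nu(0)$ be regular data with $\lambda_\nu(0)$ uniformly bounded, $M_\nu\to M$, $N_\nu(B_i)\to N_i$, and
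\[
\sup_{B_i}\big|(r,\eta,l)-(r_i,\eta_i,l_i)\big|\to0\qquad\text{at }t=0 .
\]
Then $T_*(f_\nu(0))\to\infty$, and at each time $t\ge0$ the bunches concentrate at $(r_i(t),\eta_i(t))$.
\end{prop}

\begin{proof}
Fix $T$. Let $t_*\le T$ be the supremum of the times $t\le T$ such that the solutions exist on $[0,t]$ for large $\nu$ and concentrate as claimed at every time in $[0,t]$. We will show that this property holds at $t_*$ and, if $t_*<T$, slightly beyond $t_*$. We drop the index $\nu$; all constants are independent of it.

\medskip\noindent\emph{Step 1: Uniform bounds beyond $t_*$.} Let $3r_0\doteq\min_{i,\,t\le T}r_i(t)$. Choose a time $t_0>t_*-r_0/2$ with the above property, and a finite grid in $[0,t_0]$ of mesh at most $r_0$ containing both endpoints. Outside a set of measure $o(1)$, the particles satisfy $r>2r_0$ at all grid times. Since $|\dot r|\le1$, they satisfy $r>r_0$ up to time $t_0+r_0$, as long as the solution exists. The initial energies are uniformly bounded, and $l$ is uniformly bounded below.

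Theorem \ref{thm:axis} therefore shows that the solutions exist on $[0,t_*+r_0/2]$ with $E\le P$. Thus \emph{all} particles satisfy $r\ge l/P\ge1/C$. By Lemma \ref{lem:ext}, $Z$ is uniformly bounded. Along particles, $r$ and $\eta$ are then uniformly bounded and uniformly Lipschitz in $t$, and $\tau$ is bounded above and below. In particular, the bunches concentrate at $(r_i(t_*),\eta_i(t_*))$ at time $t_*$. From now on, assume that $t_*<T$.

\medskip\noindent\emph{Step 2: Separation of the bunches.} We claim that there is a $\delta>0$ with the following property. If shell $i$ lies outside shell $i'$ just after $t_*$, then for all pairs $(a,a')\in B_i\times B_{i'}$ outside a set of measure $o(1)$,
\begin{equation}\label{eq:sep}
r_a(t)-r_{a'}(t)\ge C^{-1}(t-t_*)-o(1)\qquad\text{for }t_*\le t\le t_*+\delta .
\end{equation}
This is clear if $r_i(t_*)>r_{i'}(t_*)$. Otherwise the two shells cross at $t_*$, and $\eta_i(t_*)>\eta_{i'}(t_*)$. Let the constant $\theta$ be the midpoint of these two values. For small $\delta$, and outside a set of pairs of measure $o(1)$, both $\eta_a-\theta$ and $\theta-\eta_{a'}$ are bounded below by a positive constant on our interval. For these pairs we may also assume that $\xi_{aa'}(t_*)=o(1)$, so the integral in \eqref{eq:xidot} is $O(\delta)+o(1)$. Hence $\dot\xi_{aa'}\ge1/C$ if $\delta$ is small, and \eqref{eq:sep} follows.

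Fix a bunch $B=B_i$. For $a,a'\in B$, let $\Omega_{aa'}(t)$ be the $N$-measure of the set of particles outside $B$ whose radius lies between $r_a$ and $r_{a'}$. Define the \emph{overlap}
\[
\mathcal O(t)\doteq\iint_{B\times B}\Omega_{aa'}\,dN\,dN .
\]
By \eqref{eq:sep}, $\mathcal O(t)\to0$ for each $t\in(t_*,t_*+\delta]$. Since $\mathcal O$ is bounded,
\begin{equation}\label{eq:overlap}
\int_{t_*}^{t_*+\delta}\mathcal O\,dt\to0 .
\end{equation}

\medskip\noindent\emph{Step 3: The internal energy of a bunch.} Let $\bar r(t)$, $\theta(t)$ and $\bar\tau(t)$ be the averages of $r$, $\eta$ and $\tau$ over $B$. Define $\xi_{aa'}$ by \eqref{eq:xi} with this $\theta$, and set
\[
\zeta_a\doteq\eta_a-\theta,\qquad s_a\doteq\frac12\int_B\sgn(r_a-r_{a'})\,dN(a'),\qquad G(t)\doteq\frac{\varpi(1+2rb)}{r^2}\Big|_{(r,l)=(\bar r(t),\,l_i)} .
\]
The function $G$ is uniformly Lipschitz and uniformly positive. We will estimate
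\[
\mathcal E\doteq\frac12\int_B\zeta^2\,dN+\frac G4\iint_{B\times B}|\xi_{aa'}|\,dN\,dN .
\]
Errors will be measured by
\[
d_a\doteq|\zeta_a|+|r_a-\bar r|+|l_a-l_i|,\qquad e_a\doteq d_a+\int_B(d_{a'}+\Omega_{aa'})\,dN(a')+\mathcal O .
\]
Note that $\int_Be\,dN\le Ce_a$ for every $a\in B$. Since $|r_a-r_{a'}|\le|\xi_{aa'}|$, and since the radii and $\Omega$ are bounded, we have
\begin{equation}\label{eq:e2}
\int_Be_a^2\,dN\le C(\mathcal E+\mathcal O)+o(1).
\end{equation}

The fields change by an amount of order one across the bunch, but $\tau$ does not. Indeed, by \eqref{eq:radial}, the function $U(r)\doteq\mu-\log\cosh(\theta+\psi)$ satisfies
\[
dU=e^\lambda\frac\varpi r\sinh\chi\,\big(\tanh\chi-\tanh(\theta+\psi)\big)\,dN+O(1)\,dr .
\]
The coefficient of $dN$ is $O(|\zeta|)$ on $B$ and is bounded on the other bunches. Also, $\log\tau_a=U(r_a)+O(|\zeta_a|)$. Integrating $dU$ from $r_{a'}$ to $r_a$ and averaging over $a'\in B$, we obtain
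\begin{equation}\label{eq:tau}
\tau_a=\bar\tau+O(e_a).
\end{equation}

Next, let $\bar b\doteq b(\bar r,l_i)$ and $F(r)\doteq c\bar b-k$, so that $\dot\eta_a=F(r_a)+O(d_a)$. By \eqref{eq:radial} and \eqref{eq:dc},
\[
dF=-\tau\frac{\varpi(1+rb+r\bar b)}{r^2}\,dN+O(1)\,dr .
\]
In view of \eqref{eq:tau}, the coefficient of $dN$ equals $-\bar\tau G+O(e)$ on $B$. The signed measure of the part of $B$ between $r_{a'}$ and $r_a$ is $s_a-s_{a'}$, and $s$ has mean zero. Integrating and averaging as before, we find
\begin{equation}\label{eq:zeta}
\dot\zeta_a=-\bar\tau Gs_a+O(e_a).
\end{equation}
Finally, \eqref{eq:xidot} and \eqref{eq:tau} give
\begin{equation}\label{eq:xi2}
\dot\xi_{aa'}=\bar\tau(\zeta_a-\zeta_{a'})+O\big(e_a^2+e_{a'}^2+|\xi_{aa'}|\big).
\end{equation}

From \eqref{eq:zeta} and \eqref{eq:xi2} we obtain, for almost every $t$,
\begin{align*}
\frac d{dt}\,\frac12\int_B\zeta^2\,dN&=-\bar\tau G\int_Bs\zeta\,dN+O\Big(\int_Be^2\,dN\Big),\\
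\frac d{dt}\,\frac G4\iint_{B\times B}|\xi_{aa'}|\,dN\,dN&=\bar\tau G\int_Bs\zeta\,dN+O\Big(\mathcal E+\int_Be^2\,dN\Big).
\end{align*}
The main terms cancel. By \eqref{eq:e2}, $\dot{\mathcal E}\le C(\mathcal E+\mathcal O)+o(1)$. Since $\mathcal E(t_*)=o(1)$, Gronwall's inequality and \eqref{eq:overlap} show that $\mathcal E\to0$ uniformly on $[t_*,t_*+\delta]$.

\medskip\noindent\emph{Step 4: Identification of the limit.} Any subsequence has a further subsequence along which the averages $(\bar r,\theta)$ of all bunches converge uniformly on $[t_*,t_*+\delta]$. By Step 3, the bunches concentrate at the limiting curves. By \eqref{eq:sep}, the limiting radii are distinct for $t>t_*$, and they are ordered as the shells are just after $t_*$. Lemma \ref{lem:average} and dominated convergence show that the limiting curves solve \eqref{eq:shell} for this ordering. They agree with the given trajectory at $t_*$. After decreasing $\delta$ so that $(t_*,t_*+\delta]$ contains no crossing, uniqueness for \eqref{eq:shell} shows that they agree on the whole interval. This contradicts the definition of $t_*$, so $t_*=T$.
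\end{proof}

\subsection{Weak density of data with a long time of existence}

\begin{prop}\label{prop:weakdense}
For every configuration with distinct radii, there are smooth data $f_\nu(0)$ as in Proposition \ref{prop:limit}. Consequently, let $f_0$ be a regular datum with $l>0$ on its support, and let $T<\infty$. Then there are smooth regular data $f'_\nu$ with $T_*(f'_\nu)>T$ such that $f'_\nu\rightharpoonup f_0$ and $\supp f'_\nu$ lies within distance $o(1)$ of $\supp f_0$.
\end{prop}

\begin{proof}
Given a configuration, let $m^\nu(r)$ be a smooth non-decreasing function which rises from $m_{i-1}$ to $m_i$ on $[r_i,r_i+1/\nu]$ and is locally constant elsewhere. We define $f_\nu(0)$ as $(4\pi r^2)^{-1}\partial_rm^\nu$ times a smooth bump function of the momenta, normalised so that its integral against $E\,dv$ is $1$. On the $i$-th interval, we take the bump to be supported where
\[
|l-l_i|\le\frac1\nu,\qquad\Big|\sqrt{1-2m^\nu/r}\;\frac w\varpi-y_i\Big|\le\frac1\nu .
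\]
The mass function of this datum is $m^\nu$. By \eqref{eq:radial} and \eqref{eq:dc}, the contributions of the particles to $N$, $\psi$ and $m$ are related by
\[
dN=\frac{dm}{\varpi z},\qquad d\psi=\frac{y\,dm}{z\,(r-2m)},\qquad z=\sqrt{1-2m/r+y^2}.
\]
The same relations hold across a shell, with $(r,y,l)$ frozen. Hence $N_\nu(B_i)\to N_i$. Moreover, $\psi$ and $\chi$, regarded as functions of $m$, converge uniformly to their values across the shell. Thus $\eta=\chi-\psi\to\eta_i$ uniformly on $B_i$, which proves the first assertion.

For the second assertion, we may assume that $f_0\ne0$. Given $\sigma>0$, divide $\supp f_0$, in the variables $(r,w,l)$, into finitely many Borel sets of diameter at most $\sigma$. Discard those which are null for $Ef_0\,dx\,dv$. In the remaining sets, choose points $(r_i,w_i,l_i)$ with distinct radii, numbered in increasing order. Let $m_0=0$, and let $m_i-m_{i-1}$ be the integral of $Ef_0$ over the $i$-th set. Then $m_{i-1}$ and $m_i$ both equal $m(r_i)+O(\sigma)$, so $1-2m_i/r_i$ is bounded below uniformly for small $\sigma$. Set
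\[
y_i\doteq\sqrt{1-2m_i/r_i}\;w_i/\varpi(r_i,l_i),
\]
and define $N_i>0$ by the first relation in \eqref{eq:jump}. This gives a configuration.

By Proposition \ref{prop:ae}, an arbitrarily small change of $(r_i,y_i)$, with $N_i$ and $l_i$ fixed, makes its trajectory global. We smooth the new configuration as above. By Proposition \ref{prop:limit}, the resulting datum has $T_*>T$ when $\nu$ is large. Its measure $Ef\,dx\,dv$ arises from $Ef_0\,dx\,dv$ by displacements of size $O(\sigma)$ and an arbitrarily small change of weights. Letting $\sigma\to0$ completes the proof.
\end{proof}

\section{Proof of the main results}\label{sec:proofs}

\subsection{The number of particles approaching the axis}

The next lemma rests on the bound $\int d\beta\le1$, which also appears in \cite[Lemma 1]{And10}.

\begin{lem}\label{lem:flux}
Let $f$ be a classical solution on $[0,T]$ whose datum is supported in $\{l\ge l_0,\ r\ge4R\}$. The set of particles which enter $\{r<2R\}$ during $[0,T]$ has $N$-measure at most $4RT/l_0$.
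\end{lem}

\begin{proof}
By \eqref{eq:radial} and $|\dot r|\le\beta$, on each slice we have
\[
d\beta=\beta\,(d\mu+d\lambda)\ge\beta\frac\varpi r\,dN\ge\frac{l_0|\dot r|}{r^2}\,dN .
\]
Hence $\int_0^T\!\int|\frac d{dt}r^{-1}|\,dN\,dt\le T/l_0$. Along each of the particles in question, the variation of $1/r$ is at least $1/(4R)$.
\end{proof}

\subsection{Density in norm}

\begin{prop}\label{prop:dense}
Let $l_0>0$, and let $f_0$ be a regular datum supported in the open set $\mathcal W\doteq\{|x|<K,\ |v|<K,\ l>l_0\}$. For every $T<\infty$, $f_0$ is a limit in the norm \eqref{eq:norm} of regular data which are supported in $\mathcal W$ and satisfy $T_*>T$.
\end{prop}

\begin{proof}
Let $M_0$ and $\lambda_0$ be the mass and the metric coefficient of $f_0$, and set $\Lambda_0\doteq M_0+\sup\lambda_0+1$. Given $0<\varepsilon<1$, fix
\[
R\doteq\min\Big\{1,\ \frac{l_0}{4K},\ \frac{\varepsilon l_0}{4(T+1)}\Big\},\qquad\Lambda_1\doteq\Lambda_0+A(R/2,T,\Lambda_0)+1,\qquad\Delta\doteq\Delta(R,\Lambda_1)\le1,
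\]
with $A$ and $\Delta$ as in Lemmas \ref{lem:ext} and \ref{lem:local}. We will say that a regular datum $\tilde f_0$ is \emph{$t$-admissible} if $T_*(\tilde f_0)>t$ and the following conditions hold:
\begin{itemize}
\item[(a)] $\supp\tilde f_0\subset\mathcal W$, $\ \sup\tilde\lambda(0,\cdot)<\Lambda_0$, and $|\tilde M-M_0|<\varepsilon$.
\item[(b)] Every particle starting at a point where $\tilde f_0\ge f_0+\varepsilon$ enters $\{r<2R\}$ during $[0,t]$.
\end{itemize}
The datum $f_0$ itself is $0$-admissible.

\medskip\noindent\emph{Step 1: Gaining time.} Let $t\le T$, and let $\bar f$ be the solution arising from a $t$-admissible datum. We will construct a $(t+\Delta)$-admissible datum.

Let $0\le\varphi(r)\le1$ be smooth, with $\varphi=1$ for $r\le R$ and $\varphi=0$ for $r\ge3R/2$. Applying Proposition \ref{prop:weakdense} to the regular datum $\varphi\bar f(t)$, we obtain data $f'_\nu\rightharpoonup\varphi\bar f(t)$ with $T_*(f'_\nu)>R/2$. For large $\nu$, they are supported in $\{r<2R,\ l>l_0\}$. Their mass functions converge uniformly to a function bounded by $\bar m(t,\cdot)$. By Lemma \ref{lem:ext}, they therefore satisfy the bounds required in Lemma \ref{lem:local} with $\Lambda=\Lambda_1$.

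We now prescribe, at time $t$,
\[
f_\nu(t)\doteq f'_\nu+(1-\varphi)\bar f(t).
\]
By Theorem \ref{thm:stab}, applied backwards in time, $f_\nu(t)$ is regular for large $\nu$, and its solution $f_\nu$ exists on $[0,t]$. Since $f_\nu(t)=f'_\nu$ on $\{r\le R\}$, Lemma \ref{lem:local} shows that this solution also exists beyond time $t+\Delta$.

It remains to check (a) and (b) for $f_\nu(0)$. The support of $f_\nu(t)$ lies within $o(1)$ of that of $\bar f(t)$. Condition (a) thus follows, for large $\nu$, from the convergence of the characteristics, of $\lambda_\nu$ and of $M_\nu$.

Suppose that (b) fails along a subsequence. Then there are particles of $f_\nu$ which remain in $\{r\ge2R\}$ during $[0,t]$, and whose positions $a_\nu(0)$, $a_\nu(t)$ in phase space satisfy
\[
\bar f(t,a_\nu(t))=f_\nu(t,a_\nu(t))=f_\nu(0,a_\nu(0))\ge f_0(a_\nu(0))+\varepsilon .
\]
The points $a_\nu(t)$ lie in the compact set $\supp\bar f(t)$. Passing to a subsequence, the particles converge uniformly to a particle of $\bar f$. This particle remains in $\{r\ge2R\}$ during $[0,t]$, and it starts at a point where $\bar f(0)\ge f_0+\varepsilon$. This contradicts (b) for $\bar f$.

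\medskip\noindent\emph{Step 2: The size of the perturbation.} The number $\Delta$ is the same at each application of Step 1. After finitely many applications, we obtain a $t$-admissible datum $\tilde f_0$ with $T<t\le T+1$. On $\mathcal W$ we have $r>l_0/K\ge4R$. By (b) and Lemma \ref{lem:flux}, the set $\{\tilde f_0\ge f_0+\varepsilon\}$ has $\tilde N$-measure at most $\varepsilon$. Since $d\tilde N\ge\tilde f_0\,dx\,dv$, it follows that
\[
\iint(\tilde f_0-f_0)_+\,dx\,dv\le(1+|\mathcal W|)\,\varepsilon .
\]
Using (a), we conclude that
\[
l_0\|\tilde f_0-f_0\|\le\iint E|\tilde f_0-f_0|=2\iint E(\tilde f_0-f_0)_++M_0-\tilde M\le C(K)\,\varepsilon .
\]
As $\varepsilon$ was arbitrary, the proof is complete.
\end{proof}

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:generic} and of Corollary \ref{cor:wcc}}

For $T>0$, let $\mathcal G_T$ be the union of all open sets $\mathcal U\subset\mathcal X$ with the following properties:
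\begin{itemize}
\item All regular data in $\mathcal U$ satisfy $T_*>T$, and their solutions obey a common bound for $E$ on $[0,T]$.
\item For any two of these solutions, and all $t\le T$,
\[
\|f(t)-f'(t)\|+\sup_r|(\lambda,\mu,\psi)-(\lambda',\mu',\psi')|\le1/T .
\]
\end{itemize}
Convergence in $\mathcal X$ implies the hypothesis of Theorem \ref{thm:stab}. Hence the open set $\mathcal G_T$ contains every regular datum in $\mathcal X$ which has $T_*>T$ and $l>0$ on its support. By Proposition \ref{prop:dense}, such data are dense. This proves Theorem \ref{thm:main}. Corollary \ref{cor:wcc} follows from it, from Lemma \ref{lem:scri} below, and from the density of smooth data.

By Baire's theorem, $\mathcal G\doteq\bigcap_{T\in\mathbb N}\mathcal G_T$ is a dense $G_\delta$ set. Let $f_0\in\mathcal G$, and let regular data $f_\nu(0)$ converge to $f_0$ in $\mathcal X$. Then $T_*(f_\nu(0))\to\infty$, and $(f_\nu,\lambda_\nu,\mu_\nu,\psi_\nu)$ is a Cauchy sequence on each bounded time interval. Interlacing two sequences shows that the limit depends only on $f_0$.

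On bounded time intervals the momenta are uniformly bounded. Therefore $\rho,j,p,p_T$ converge in $L^1(r\,dr)$ uniformly in $t$, and $k$ converges locally uniformly on $\{r>0\}$. After substituting \eqref{eq:E1} for $\mu_r$ and $\lambda_t$ in \eqref{eq:E2}, every equation in Definition \ref{def:weak} is affine in $f$, with coefficients that converge locally uniformly. The limit is thus a weak solution, and Theorem \ref{thm:generic} is proved. \qed

\appendix

\section{The dynamics of crossing shells}\label{app:shell}

In this section, we will prove Proposition \ref{prop:ae}. We write $h\doteq e^{-\lambda}$, so that $z^2-y^2=h^2=1-2m/r$. On either side of a shell, we have $\beta_\pm=\tau z_\pm/h_\pm^2$.

\medskip\noindent\emph{Step 1: Conservation of the masses.} We claim that, between crossings,
\begin{equation}\label{eq:cons}
\dot m_i=0,\qquad\dot\psi_i=\kappa_i\qquad\text{for }0\le i\le n .
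\end{equation}
In particular, the condition $m_0=0$ is preserved. The claim is clear for $i=n$. Consider one shell, and let a prime denote $\tau^{-1}d/dt$, so that $r'=y$. By \eqref{eq:jump} and \eqref{eq:shell},
\[
\eta'+\frac{\kappa_\pm}\tau=F_\pm-\frac{z_\pm m_\pm}{h_\pm^2r^2},\qquad F_\pm\doteq z_\mp b\pm\frac q{2r}.
\]
Differentiating $(y,z_\pm)=h_\pm(\sinh\chi_\pm,\cosh\chi_\pm)$, we see that \eqref{eq:cons} on the side $\pm$ is equivalent to
\begin{equation}\label{eq:yz}
y'=z_\pm F_\pm-\frac{m_\pm}{r^2},\qquad z_\pm'=yF_\pm .
\end{equation}
On the other hand, \eqref{eq:jump} gives
\[
z_+F_+-z_-F_-=\frac{m_+-m_-}{r^2},\qquad y(F_--F_+)=-yq\Big(b+\frac1r\Big)=q'=z_-'-z_+' .
\]
The two versions of \eqref{eq:yz} are therefore equivalent, and \eqref{eq:cons} follows by downward induction on $i$.

\medskip\noindent\emph{Step 2: An invariant volume.} On the configurations with a fixed ordering, set
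\[
\Pi_i\doteq r_i(\psi_i-\psi_{i-1})=r_i(\chi_+-\chi_-),\qquad\omega\doteq\sum_id\Pi_i\wedge dr_i .
\]
The function $\Pi_i$ depends only on the coordinates of the shells $1,\dots,i$, and
\[
\frac{\partial\Pi_i}{\partial y_i}=\frac{r_i\,q\,z_+}{h_+^2z_-}>0 .
\]
Hence $|\omega^n|$ has a smooth positive density in the coordinates $(r_i,y_i)$.

At fixed $r$, we have $dm=-r(z\,dz-y\,dy)$ and $h^2d\chi=z\,dy-y\,dz$. For $y\ne0$, it follows that
\[
r\,d\chi=\frac{z\,dm}{h^2y}+\frac{r\,dz}y .
\]
Since $dz_+=dz_-$ at fixed $r$, we obtain
\[
d\Pi_i\wedge dr_i=\frac1{\dot r_i}\,(\beta_i\,dm_i-\beta_{i-1}\,dm_{i-1})\wedge dr_i .
\]
Let $X$ be the vector field \eqref{eq:shell}. By Step 1, $dm_i(X)=0$. The sum defining $\iota_X\omega$ therefore telescopes to $\iota_X\omega=-dM$. By continuity, this also holds where some $y_i$ vanishes. Thus $X$ preserves $\omega^n$.

Passing inwards through shell $i$ acts on $(h,\psi)$ as the translation
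\[
he^{\pm\psi}\mapsto he^{\pm\psi}+qe^{\mp\eta_i}.
\]
Two such translations at the same radius commute, and they preserve positivity. Switching the ordering at a crossing therefore yields a configuration, and leaves $m$ and $\psi$ unchanged in all gaps except the one between the two shells. In particular, it preserves $M$, the sum of the momenta $\Pi$ of the two shells, and the momenta of all other shells. So it preserves the restriction of $\omega$ to the hypersurface of crossings, and hence the restriction of the flux form
\[
\iota_X\omega^n=-n\,dM\wedge\omega^{n-1}.
\]
Both vector fields are transversal to this hypersurface. It follows that the time $t$ map, which is injective, preserves the volume $|\omega^n|$ on its domain.

\medskip\noindent\emph{Step 3: A priori bounds.} By \eqref{eq:jump}, the masses $m_i$ increase with $i$, and
\[
q^2\le z_-^2-z_+^2=h_-^2-h_+^2<1 .
\]
Hence $r_i>N_i$. By \eqref{eq:radial}, $\beta$ is non-decreasing outwards, so $\beta$, $c$, $\tau$ and $|\dot r_i|$ are at most $1$.

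Let $\lambda_{\max}(t)$ be the maximum of $\lambda_+$ over all shells. It is continuous at crossings, because the value of $\lambda$ outside the crossing pair is unchanged and exceeds the value between the two shells. Between crossings, Step 1 gives
\[
|\dot\lambda_+|=e^{2\lambda_+}\frac{m_+|\dot r_i|}{r_i^2}\le\frac{\beta_+m_+}{r_i^2}\le\frac1{2N_i}.
\]
Thus $\lambda_{\max}$ grows at most linearly. Across each shell, $\psi$ changes by no more than $\lambda$ does, so $|\psi|\le n\lambda_{\max}$. The jump of $k$ is at most $2/r_i$, and $|k_r|\le2M/r^3$ in the gaps. Hence $k$ and $\dot\eta_i$ are bounded.

Consequently, for a compact set $\mathcal K$ of initial configurations and $T<\infty$, the trajectories remain in a compact set $\mathcal K'$ of configurations for $t\le T$. On them, $(r_i,\eta_i)$ is uniformly Lipschitz in $t$.

\medskip\noindent\emph{Step 4: Degenerate configurations are avoided.} Let $\mathcal K$ consist of configurations with distinct radii. Suppose that a trajectory starting in $\mathcal K$ has a maximal time of existence $t_*\le T$. By Step 3, $(r_i,\eta_i)$ has a limit as $t\to t_*$. This limit must be degenerate: near any other configuration, at most one crossing occurs and the trajectory continues.

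Let $\delta>0$, and consider the last integer multiple of $\delta$ which is smaller than $t_*$. At that time, at least one of the following holds:
\begin{itemize}
\item Two different pairs of shells satisfy $|r_i-r_{i'}|\le C\delta$.
\item One pair of adjacent shells satisfies $|r_i-r_{i'}|+|\eta_i-\eta_{i'}|\le C\delta$.
\end{itemize}
In the second case, evaluating $y=h\sinh(\eta+\psi)$ in the gap between the two shells gives $|y_i-y_{i'}|\le C\delta$. These conditions therefore define a subset of $\mathcal K'$ of volume $O(\delta^2)$. By Step 2, the initial configurations in question have outer volume at most $(T/\delta+1)\,O(\delta^2)$. We let $\delta\to0$, and then take a countable union over $\mathcal K$ and $T$. \qed

\section{Schwarzschild time and the length of $\mathcal I^+$}\label{app:scri}

Let $f_0\in\mathcal X$ be smooth, and let $\mathcal Q$ be the spherical quotient of its maximal development. In this section, $(u,v)$ denote null coordinates on $\mathcal Q$, with metric $-\Omega^2du\,dv$. The following is the quantity used in \cite{ChrCQG} to define the completeness of $\mathcal I^+$, up to normalisation.

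\begin{defn}\label{def:length}
Let $r_1\doteq\max\{K,4M\}$, and let $C_0$ be the outgoing null cone issuing from the sphere $\{t=0,\ r=r_1\}$. From each point of $C_0$, consider the future directed, ingoing radial null geodesic with $dr/ds=-1$ initially. We define $\mathfrak L(f_0)$ as the lower limit of the affine lengths of these geodesics, as the point tends to infinity along $C_0$.
\end{defn}

\begin{lem}\label{lem:scri}
We have $\mathfrak L(f_0)\ge T_*(f_0)/(4e^2)$.
\end{lem}

\begin{proof}
In Cartesian variables, the coefficients of the Vlasov equation are as smooth as $f$. Smoothness therefore propagates on $[0,T_*)$ by the usual linear estimates for higher derivatives. The classical solution is globally hyperbolic, so it is a part of the maximal development. Fix $T<T_*$, and set
\[
\kappa\doteq\frac{\partial_vr}{1-2m/r},\qquad\bar\kappa\doteq\frac{-\partial_ur}{1-2m/r},\qquad\text{so that }\ \Omega^2=4\kappa\bar\kappa\Big(1-\frac{2m}r\Big).
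\]
We have $\partial_ur<0$ throughout the future development. Where $\partial_vr>0$, the constraint equations give (see \cite[Section 2.4]{Mos} and \cite[Section 8]{DR})
\begin{equation}\label{eq:null}
\partial_um\le0\le\partial_vm,\qquad\partial_v\bar\kappa\ge0,\qquad|\partial_u\log\kappa|\le\frac{2|\partial_um|}{r-2m}.
\end{equation}

Let $\mathcal D$ be the future domain of dependence of $\Sigma\doteq\{t=T,\ r\ge r_1\}$. As long as $\partial_vr>0$ in $\mathcal D$, we have $r\ge r_1$ and $0\le m\le M$. Hence $2m/r\le1/2$, which prevents $\partial_vr$ from vanishing. These bounds thus hold on all of $\mathcal D$.

We use the extension principle of \cite[Theorem 1]{DR}: if a null rectangle away from the axis, with its future vertex removed, lies in $\mathcal Q\cap\{\partial_vr\ge0\}$, then the vertex also lies in $\mathcal Q$. It implies that $\mathcal D$ is the whole coordinate triangle with base $\Sigma$. Consequently, every ingoing ray starting sufficiently far out on $C_0$ meets all the outgoing rays issuing from
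\[
\Gamma\doteq\{r=r_1,\ 0\le t\le T\}.
\]
Along the corresponding segment of the ingoing ray, $r\ge r_1$ and $0\le m\le M$.

On this segment, $\kappa\,dr/ds$ is constant by the geodesic equation, and $\kappa$ changes by at most a factor $e$ by \eqref{eq:null}. Hence $ds\ge(2e)^{-1}\bar\kappa\,du$. Since $\bar\kappa$ is non-decreasing in $v$, the affine length of the segment is at least $(2e)^{-1}\int_\Gamma\bar\kappa\,du$.

Along $\Gamma$ we have $\bar\kappa\,du=\kappa\,dv$ and $\Omega^2du\,dv=e^{2\mu}dt^2$, so that $\bar\kappa\,du=\frac12\beta\,dt$. Finally, $\partial_r\log\beta\le2\partial_rm/(r-2m)$ gives $\beta\ge e^{-1}$ for $r\ge r_1$. The affine length is therefore at least $T/(4e^2)$, and we let $T\to T_*$.
\end{proof}

\end{document}
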